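# Toda systems on compact surfaces: existence on the sphere and the degree in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the SU(3) Toda system on the sphere has a solution for all nonresonant parameters and all positive weights, although its Leray–Schauder degree vanishes outside a bounded set of parameters. The method also gives solutions in higher rank and for the Neumann problem on the disc. We compute the degree of the Toda system of every simple Lie algebra on every compact surface, with or without boundary and with arbitrary interior singular sources.

## 1. Introduction

Let $M$ be a compact connected Riemannian surface of area one, possibly with boundary. Let $A=(a_{ij})$ be the Cartan matrix of a complex simple Lie algebra of rank $n$. For $\rho_i>0$, the Toda system is

$$-\Delta u_i=\sum_j a_{ij}\rho_j\Big(\frac{h_je^{u_j}}{\int_M h_je^{u_j}}-1\Big),\qquad \int_M u_i=0,\tag{1}$$

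with Neumann conditions on $\partial M$. The weights $h_i$ are smooth and positive outside a finite set $S$ of interior points, called sources. In a conformal coordinate at $p\in S$, $h_i$ is $|z|^{2\gamma_{p,i}}$ times a smooth positive function, with $\gamma_{p,i}>-1$.

For $n=1$ and $S=\emptyset$, the low energy sublevels are barycenter spaces. Ahmedou and Kallel [AK] computed their topology when $M$ has boundary. Such a computation has two uses: the Euler characteristic gives the degree, and the homology gives solutions when the degree vanishes, as in Djadli's theorem on the sphere [Dj]. For systems, no general model of the sublevels is known. We obtain both kinds of conclusion without one.

### Previous results

For SU(3) without sources and $\rho_i\notin4\pi\mathbb N$, solutions exist on closed surfaces of positive genus, by Battaglia, Jevnikar, Malchiodi and Ruiz [BJMR]. On the sphere they exist if $\min\rho_i<8\pi$, by Jevnikar, Kallel and Malchiodi [JKM], following [MN, MR].

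The scalar degree is due to Chen and Lin [CL]. Lee, Li, Wei, Yang and Zhang [L1, L2] recently computed the SU(3) degree on closed surfaces, and Hu, Wang and Zhang [HWZ] did so with boundary. Without sources, this degree vanishes on the sphere when $\max\rho_i>16\pi$, and on the disc when $\max\rho_i>8\pi$. The min–max theorem of [HJM] needs two boundary components. Thus existence on the sphere was open throughout the region $\min\rho_i>8\pi$, $\max\rho_i>16\pi$.

For other Lie algebras there are a priori estimates in types $A,B,C,G_2$ [LYZ], a classification of blow-up masses for constant coefficients [Ni], and partial degree formulas in rank two (see [LLWY] and the account in [L1]). I know of no general degree formula beyond SU(3).

### Notation

Put $r=\rho/4\pi$. Inequalities between vectors are componentwise. Choose $d_i>0$ with $d_ia_{ij}=d_ja_{ji}$, and give $\mathbb R^n$ the inner product $(m,m')=\sum d_ia_{ij}m_im'_j$, with norm $|\cdot|$. Write $\alpha_i(m)=(Am)_i$.

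The Weyl group $W$ is generated by $s_im=m-\alpha_i(m)e_i$. The positive coroots $\Phi^+$ are the nonnegative vectors in $\bigcup_i We_i$. The Coxeter number is $\kappa=2|\Phi^+|/n$. Define $\mu_0$ and $\mu_p$ by $\alpha_i(\mu_0)=1$ and $\alpha_i(\mu_p)=1+\gamma_{p,i}$, with $\gamma_{p,i}=0$ for $p\notin S$. Set

$$D_\mu(x)=\sum_{w\in W}\det(w)\,x^{\mu-w\mu},\qquad D=D_{\mu_0}=\prod_{\beta\in\Phi^+}(1-x^\beta),\qquad E=\prod_i(1-x_i).$$

We write $x^\ell=(x_1^\ell,\dots,x_n^\ell)$ for a scalar $\ell$. Let

$$\Gamma=[0,\infty)^n\cap\Big(\mathbb Z^n+\sum_{p\in S}(\mu_p-W\mu_p)\Big),$$

with $\frac12\mathbb Z^n$ in place of $\mathbb Z^n$ if $\partial M\ne\emptyset$. Call $r$ *nonresonant* if $r_i\neq m_i$ for all $i$ and all $m\in\Gamma$.

### New results

**Theorem A.** Let $S=\emptyset$. In each of the following cases, (1) has a solution for every metric and all smooth positive weights.

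1. The group is SU(3), $M=S^2$, and $\rho_1,\rho_2\notin4\pi\mathbb N$.
2. $M=S^2$, $\kappa$ is a prime power, $r_i\notin\mathbb N$, and $r_i>4\mu_{0,i}-\kappa$ for all $i$. For SU($N$), this means that $N$ is a prime power and the nonintegers $r_i$ exceed $2i(N-i)-N$.
3. The group is SU(3), $M$ is a disc, $\rho_1,\rho_2\notin2\pi\mathbb N$, and $\lfloor\rho_1/2\pi\rfloor+\lfloor\rho_2/2\pi\rfloor$ is not divisible by 3.

With [BJMR], part 1 settles nonresonant existence for the regular SU(3) system on all closed orientable surfaces.

**Theorem B.** For every $A$, $M$ and $S$, and every nonresonant $r$, the solutions of (1) are uniformly bounded. The Leray–Schauder degree is $\sum_{m<r}c_m$, where

$$\sum_m c_mx^m=D(x)^{\chi(M)-|S|}\prod_{p\in S}D_{\mu_p}(x).$$

If all $\gamma_{p,i}$ are nonnegative integers, each $D_{\mu_p}/D$ has nonnegative coefficients by Weyl's character formula. The degree is then positive whenever $\chi(M)\le0$, so (1) is solvable. For $n=1$ and $S=\emptyset$, Theorem B agrees with the Euler characteristics in [AK].

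Theorem A follows from a general criterion.

**Theorem C.** Let $S=\emptyset$, let $r$ be nonresonant, and let $\ell\ge\kappa-1$ be a prime power. Then (1) is solvable for every metric and all positive weights

- on the sphere, if the coefficient of $x^{\lfloor r\rfloor}$ in $\dfrac{D(x)^2}{E(x)E(x^\ell)}$ is nonzero;
- on the disc, if the coefficient of $x^{\lfloor 2r\rfloor}$ in $\dfrac{D(x^2)}{E(x)\prod_i(1+x_i^\ell)}$ is nonzero.

These coefficients are fixed point indices in a cone of $\ell$-fold symmetric, angularly monotone densities. If (1) has no solution for some weights, its low sublevels are acyclic. Smith theory and rearrangement carry acyclicity to the cone, and this forces the index to vanish.

**Credit for methods.** Holonomy was used for Toda systems in [JW], and the congruence in Lemma 2 appears for SU(3) in [L2]. The scheme of §3, with small fixed multipliers and localization, appears for SU(3) in [HWZ]. Lemma 6 imitates Kac's proof of the Weyl character formula [Ka, §10.4], with the Pohozaev identity in place of the Casimir operator. Indices in cones of angularly monotone functions go back to Dancer; see [AG].

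## 2. Concentration

If $\partial M\ne\emptyset$, we pass to the conformal double, with its reflection $\iota$, and seek $\iota$-invariant solutions. On the double, $r$ and $\Gamma$ become $2r$ and $2\Gamma$.

A conformal change of metric only changes the weights. Indeed, if $-\Delta_0\varphi\,dv_0=dv_0-dv$, replace $u_i$ by $u_i-(A\rho)_i\varphi$. So we may assume that $M$ is closed and smooth, and round if it is a sphere. To accommodate doubling, we allow the positive factors of $h_i$ to be Lipschitz.

Let $G$ be the mean-zero Green kernel, with $-\Delta G(\cdot,y)=4\pi(\delta_y-1)$. In conformal charts, $G+2\log|z-z'|$ is smooth. Put $\omega_i=h_i\,dv$. For $f\in C(M)^n$ define

$$\sigma_i=f_i\omega_i,\qquad u_i=\sum_ja_{ij}G\sigma_j,\qquad (T_rf)_i=\frac{r_ie^{u_i}}{\int e^{u_i}\omega_i}.$$

The vector $\sigma(M)$ is the *mass* of $f$. The map $T_r$ is completely continuous, and its fixed points correspond to solutions of (1).

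We use the fixed point index on convex sets and their open subsets, with its additivity, homotopy, product and commutativity properties [GD]. By commutativity, $\operatorname{ind}T_r$ is the degree of (1). We also use the following fact [IV].

**(S)** The index of an $S^1$-equivariant compact map on an invariant open subset of a Banach space equals the index of its restriction to the fixed subspace.

We need slightly more general kernels $\mathcal K=bG+b'$. Here $b,b'$ are smooth and symmetric, and $b=1$ near the diagonal over an open set $U\subset M$. For constants $\lambda_i>0$ consider

$$f_i=\lambda_ie^{u_i},\qquad u_i=\sum_ja_{ij}\mathcal K\sigma_j.\tag{2}$$

**Lemma 1.** Let $Y$ be a smooth vector field supported in $U$, vanishing at every source where some $h_i$ is not smooth. Solutions of (2) satisfy

$$\sum_id_i\int\operatorname{div}_{\omega_i}Y\,d\sigma_i+\frac12\sum_{i,j}d_ia_{ij}\iint(Y_x+Y_y)\mathcal K\,d\sigma_i(x)\,d\sigma_j(y)=0.\tag{3}$$

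The function $(Y_x+Y_y)\mathcal K$ is bounded.

*Proof.* Integrating the divergence of $f_iY$ gives $\int(\operatorname{div}_{\omega_i}Y+Yu_i)\,d\sigma_i=0$. Multiply by $d_i$, sum, and symmetrize in $x,y$. The singular part of $(Y_x+Y_y)\mathcal K$ is $-2(Y(x)-Y(y))\cdot(x-y)/|x-y|^2$, which is bounded. ∎

**Lemma 2.** On a disc, let $g_i^k=|z|^{2\gamma_i}e^{v_i^k}$, where $\gamma_i>-1$ and $v^k\in W^{2,q}$ for some $q>1$. Suppose that

$$-\Delta v^k=4\pi Ag^k+\eta^k,\qquad g^k\,dx\rightharpoonup\sigma,\qquad\lim_{t\to0}\limsup_k\int_{B_t}|\eta^k|=0.$$

If $\alpha_i(\mu)=1+\gamma_i$ and $m=\sigma(\{0\})$, then $\mu-m\in W\mu+\mathbb Z^n$.

*Proof.* By approximation we may take $v^k$ smooth. We omit the index $k$. View $e_j$ as the simple coroots and $\alpha_j$ as the simple roots. Choose Chevalley generators with $[X_i^+,X_j^-]=\delta_{ij}e_j$. Put $\psi=A^{-1}(\log g_i)_i$ and

$$\mathcal A=\tfrac12(\partial\psi-\bar\partial\psi)+\sum_j\sqrt{\pi g_j}\,(X_j^+dz-X_j^-d\bar z).$$

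This is a connection on the punctured disc for the compact simply connected group. Since $\alpha_j(\psi)=\log g_j$, the $X_j^\pm$ components of its curvature cancel. The curvature is therefore

$$-\tfrac14(\Delta\psi+4\pi g)\,dz\wedge d\bar z=\tfrac14A^{-1}\eta\,dz\wedge d\bar z.$$

In radial gauge, the holonomies of two concentric circles in $B_t$ thus differ by at most $C\int_{B_t}|\eta|$.

The holonomy on $|z|=t$ differs by at most $C\sum_j\oint\sqrt{g_j}\,ds$ from the holonomy of the first term of $\mathcal A$. By the divergence theorem, the latter is

$$\exp\Big(-2\pi i\Big(\mu-\mu_0-\int_{B_t}g-\frac1{4\pi}\int_{B_t}A^{-1}\eta\Big)\Big).$$

For fixed $k$ and $t\to0$, the holonomy therefore tends to $\exp(-2\pi i(\mu-\mu_0))$.

By Cauchy–Schwarz, some circle of radius in $(t,2t)$ has $\sum_j\oint\sqrt{g_j}\,ds\le C(\int_{B_{2t}\setminus B_t}|g|)^{1/2}$. Let $k\to\infty$ and then $t\to0$. The holonomy of this circle tends to $\exp(-2\pi i(\mu-\mu_0-m))$.

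The two limits are therefore conjugate. The element $\exp(2\pi i\mu_0)$ is central, conjugate elements of a maximal torus are $W$-conjugate, and the kernel of $\exp(2\pi i\,\cdot)$ is the coroot lattice $\mathbb Z^n$. The claim follows. ∎

**Proposition 3.** Let $f^k$ solve (2) with bounded masses. The kernels may vary in a compact family, and the weights by factors $e^{b_i^k}$ with $b_i^k$ bounded in Lipschitz norm. Assume that $f^k$ is uniformly bounded outside a compact subset of $U$. Along a subsequence, $\sigma^k\rightharpoonup\sigma$, $\lambda^k\to\lambda\in[0,\infty)^n$, and the following hold.

(a) $\sigma$ has finitely many atoms. At an atom $p$, the vector $m=\sigma(\{p\})$ satisfies $\mu_p-m\in W\mu_p+\mathbb Z^n$ and $|\mu_p-m|=|\mu_p|$. If $p\notin S$, then $m\in\mathbb Z^n$.

(b) $u^k$ converges locally uniformly away from the atoms. In particular, $\sigma_i$ is purely atomic if $\lambda_i=0$.

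(c) If there is an atom, then some $\lambda_i=0$.

*Proof.* The $u^k$ are bounded in every $L^q$, $q<\infty$. Jensen's inequality bounds $\int e^{u^k_i}\omega_i$ below, so $\lambda^k$ is bounded. We may assume that $u^k\to u=A\mathcal K\sigma$ almost everywhere.

(a) Near $p$ write $\omega_i=|z|^{2\gamma_i}e^{b_i}dx$, and put $v^k_i=u_i^k+\log\lambda_i^k+b_i(0)$. Lemma 2 applies, since $|\eta^k|\le C|z||g^k|+C$. This gives the congruence. As $\mu_0-W\mu_0\subset\mathbb Z^n$, atoms outside $S$ have integer masses, so there are finitely many.

Next apply (3) with $Y=\zeta(z/\varepsilon)\,z\cdot\nabla$, where $\zeta=1$ on $B_1$ and $\zeta=0$ outside $B_2$. Both integrands are bounded uniformly in $\varepsilon$. The first is $2+2\gamma_i+o(1)$ on $B_\varepsilon$ and zero outside $B_{2\varepsilon}$. The second is $-2+o(1)$ on $B_\varepsilon\times B_\varepsilon$, and is $o(1)$ if either point lies outside $B_{\sqrt\varepsilon}$. Letting $k\to\infty$ and then $\varepsilon\to0$ gives

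$$\sum_id_im_i\big(2(1+\gamma_i)-(Am)_i\big)=0.\tag{4}$$

This says that $2(\mu_p,m)=(m,m)$, or $|\mu_p-m|=|\mu_p|$.

(b) We use the Brezis–Merle estimate [BM]: for each $q<\infty$, $e^{|u^k|}$ is bounded in $L^q$ near any point where the mass is small enough. Away from the atoms, $f_i^kh_i$ is thus locally bounded in some $L^{q}$ with $q>1$. Hence $u^k$ is locally bounded and equicontinuous there.

(c) The mean of $u_i$ on $|z|=t$ is $(2(Am)_i+o(1))\log(1/t)$. Jensen's inequality on circles and Fatou's lemma give

$$(Am)_i>1+\gamma_i\ \Longrightarrow\ \int e^{u_i}\omega_i=\infty\ \Longrightarrow\ \lambda_i=0.\tag{5}$$

By (4), the hypothesis of (5) holds for some $i$. ∎

Apply this to fixed points of $T_r$. An atom would make some $\sigma_i$ purely atomic, and then $r$ would be resonant. So for nonresonant $r$ the fixed point set is compact, and its index does not depend on the positive factors of the weights.

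## 3. The mass series and localization

In this section, indices are taken in one of the following *classes*: all of $C(M)^n$, the cone of §5, or the $\iota$-invariant part of either. Weights are chosen to respect the class.

Consider the map $f\mapsto(\lambda e^{u_i})_i$ with one scalar $\lambda>0$. By Proposition 3, as $\lambda\to0$ the masses of its fixed points, within any bounded range, approach the discrete set $\Gamma$. For small $\lambda$, the fixed points with mass near a given $m\in\Gamma$ form an isolated compact set. Its index $c_m$ is independent of $\lambda$. Define the *mass series*

$$Z=\sum_{m\in\Gamma}c_mx^m.$$

Fixed points with mass near $0$ tend uniformly to $0$, and the map is uniformly small on the unit ball. Hence $c_0=1$.

**Lemma 4.** For nonresonant $r$, $\operatorname{ind}T_r=\sum_{m<r}c_m$. Consequently $Z$ is independent of the positive factors of the weights.

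*Proof.* Use the homotopy

$$f\mapsto\Big(\min\Big\{\lambda,\frac{r_i}{\int e^{u_i}\omega_i}\Big\}e^{u_i}\Big)_i,\qquad 0<\lambda<\infty.$$

Its fixed points have mass at most $r$. They form a compact set when $\lambda$ stays in a compact interval. Otherwise, by Proposition 3, the $i$-th minimum tends to zero for some $i$. That component then has mass $r_i$ and a purely atomic limit, which contradicts nonresonance.

For large $\lambda$, the lower bound on $\int e^{u_i}\omega_i$ shows that the fixed points are those of $T_r$, and the two maps agree near them. For small $\lambda$, the masses are near $\Gamma$, hence strictly below $r$. The fixed points are then those of $f\mapsto\lambda e^u$ with mass below $r$, and again the maps agree nearby. ∎

Fix $R>0$, and write $\equiv$ for equality of all coefficients with exponents in $[0,R)^n$. A truncated series with constant term 1 is invertible.

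Fix a small $\varepsilon$. A *piece* is one of the following models.

- A disc $\{|z|\le4\varepsilon\}$, with kernel $-2\log|z-z'|$, measures $|z|^{2\gamma_i}dx$, and function $q=-|z|^2$, $\operatorname{Re}z^2$ or $|z|^2$.
- A band $\{|\log|z||\le4\varepsilon\}$, with kernel $-2\log|z-z'|+\log|zz'|$, measures $|z|^{-2}dx$, and function $q=(\log|z|)^2$.

For a piece $c$, let $\mathcal K_c$ be its kernel, and let $U_c(j)$ be the open subset defined by the bound $j\varepsilon$. Fix a radial cutoff $\chi_c\ge0$, supported in $U_c(4)$ and equal to 1 on $U_c(3)$. For a band, take it invariant under $z\mapsto1/\bar z$.

Suppose that $M$ contains disjoint, conformally embedded pieces, and that each source is the centre of a disc piece with the same $\gamma$. Suppose also that a smooth function $\phi$ equals $q$ plus a constant on each piece, and has no critical points outside them. For the cone we take $\phi$ and the pieces rotationally symmetric. When $\iota$ is present we take them $\iota$-symmetric.

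**Lemma 5.** For every large $t$ there are series $Z_c$ with constant term 1, depending only on $t$, the model $c$ and the class, such that $Z\equiv\prod_cZ_c$. In an $\iota$-invariant class, two pieces exchanged by $\iota$ together contribute $Z_c(x^2)$.

We will only compare finitely many situations at once, so we can use the same $\varepsilon$ and $t$ in all of them.

*Proof.* Choose $\omega_i=e^{t\phi}\omega_i^0$, where $\omega_i^0$ is the model measure on each piece. Put

$$\mathcal K_s=(1-s)G+s\sum_c\chi_c(x)\chi_c(y)\mathcal K_c(x,y),\qquad 0\le s\le1.$$

These kernels are allowed in (2), with $U=\bigcup U_c(3)$. Let $V=\bigcup U_c(1)$ and $\mathcal O=\{f: f_i<1\text{ on }M\setminus V\text{ for all }i\}$.

Take solutions of (2) with $\lambda_i=\lambda\to0$ and masses at most $R+1$. Assume either that $s=0$, or that $f\in\overline{\mathcal O}$. Apply (3) to $Y=\zeta\nabla\phi$. In the first case take $\zeta=1$. In the second, take a cutoff $\zeta\geq0$ supported in $U$ and equal to 1 near $\overline V$. We obtain

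$$t\sum_id_i\int\zeta|\nabla\phi|^2d\sigma_i\le C,$$

with $C$ independent of $t$ and $s$.

An atom outside $V$ would have mass at least 1 in some component, at a point where $\zeta=1$ and $|\nabla\phi|$ is bounded below. This is impossible for large $t$. Fix such a $t$. Proposition 3(b) then gives $f\to0$ uniformly on $M\setminus V$.

Thus, for small $\lambda$, all relevant solutions at $s=0$ lie in $\mathcal O$, and none meets $\partial\mathcal O$ during the homotopy. Their masses stay near $\Gamma$. So $c_m$ can be computed in $\mathcal O$ at $s=1$.

At $s=1$ the map factors through restriction to the pieces, where it is a product of separate maps. Define $Z_c$ as the mass series of the map on $c$, restricted to the open set where $f<1$ outside $U_c(1)$. The same estimates show that $Z_c$ is well defined. They also allow us to deform the additive constant in $\phi$ to zero. Commutativity and the product property give the formula. On two exchanged pieces, an invariant function is a single unknown whose mass counts twice. ∎

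## 4. Proof of Theorem B

Write $P_\mu$ for the series of a maximum with source vector $\mu$, and $P=P_{\mu_0}$. Write $P_{\rm sad}$ and $P_{\min}$ for the series of a regular saddle and a regular minimum.

After composition with a diffeomorphism, any Morse function has its normal forms in conformal charts. We may also place the sources at maxima. Adding a cancelling pair of critical points to a Morse function on the sphere gives

$$PP_{\rm sad}\equiv1\equiv P_{\min}P_{\rm sad}.$$

So on a closed surface,

$$Z\equiv P^{\chi(M)-|S|}\prod_{p\in S}P_{\mu_p}.\tag{6}$$

For a surface with boundary, choose an invariant $\phi$ on the double with a band along each boundary circle. By (S), the series of a band can be computed on radial functions. Their limits have no atoms, so this series is 1. The interior critical points of $M$ have signed count $\chi(M,\partial M)=\chi(M)$. Hence (6) also holds here, with masses measured on $M$.

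It remains to prove that $P_\mu\equiv D_\mu$. On $S^2=\mathbb C\cup\{\infty\}$ put sources $\mu$ at $0$ and $\mu'$ at $\infty$. Use the weights

$$h_i=y^{\gamma_i}(1-y)^{\gamma_i'},\qquad y=\frac{|z|^2}{1+|z|^2},$$

and denote the mass series by $Z(\mu,\mu')$. Here

$$G(z,z')=-2\log|z-z'|+L(z)+L(z')+\text{const},\qquad L(z)=\log(1+|z|^2).\tag{7}$$

For $Y=z\cdot\nabla$ we have

$$\operatorname{div}_{\omega_i}Y=2(1+\gamma_i)(1-y)-2(1+\gamma'_i)y,\qquad (Y_z+Y_{z'})G=-2+2y(z)+2y(z').$$

So (3), for a solution of mass $m$, becomes

$$|\mu|^2-|\mu-m|^2=2\Big(\mu+\mu'-m,\ \int y\,d\sigma\Big).\tag{8}$$

Take $R$ so large that $|\mu-m|\le|\mu|$ implies $m_i<R-1$ for all $i$. Choose an integer $\Lambda>2R+2$, and put $\mu_\infty=\Lambda\mu_0$. By (4), there are no atoms of mass at most $R+1$ at a source $\mu_\infty$.

**Lemma 6.** Work in $C(S^2)^n$ or in the cone. If the coefficients of $Z(\mu,\mu_\infty)$ vanish whenever $|\mu-m|<|\mu|$, then $Z(\mu,\mu_\infty)\equiv D_\mu$.

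*Proof.* For masses at most $R+1$ we have $\alpha_i(\mu+\mu_\infty-m)>0$. So the right side of (8) is nonnegative, and every such solution has $|\mu-m|\le|\mu|$.

Put $c(v)=c_{\mu-v}$ when $\mu-v\in\Gamma\cap[0,R)^n$, and $c(v)=0$ otherwise. By the hypothesis and the preceding inequality, $c$ is supported on the sphere $|v|=|\mu|$.

Also, $T_r$ has no fixed point if all $r_j<R$ and some $r_i>R-1$. Take differences in the variables $r_j$, $j\ne i$, in Lemma 4. It follows that the sum of $c$ along each line parallel to $e_i$ is zero. Such a line meets the sphere in at most a pair $\{v,s_iv\}$. Hence $c(s_iv)=-c(v)$, and so $c(wv)=\det(w)c(v)$.

Each orbit in the support contains a vector $v=\mu-m$ with all $\alpha_i(v)\ge0$, and $m\ge0$. Then

$$0=|\mu|^2-|v|^2=\sum_id_im_i\,\alpha_i(\mu+v),$$

which forces $m=0$. So the support is $W\mu$, and $c(\mu)=c_0=1$. ∎

By (S), we may compute $Z(\mu,\mu_\infty)$ on radial functions. Their limits can have an atom only at $0$, so the hypothesis of Lemma 6 follows from Proposition 3(a). Likewise $Z(\mu_\infty,\mu_\infty)\equiv1$, because no atoms are possible.

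Now (6) gives $P_\mu P_{\mu_\infty}\equiv D_\mu$ and $P_{\mu_\infty}^2\equiv1$. Since $P_{\mu_\infty}$ has constant term 1, we get $P_{\mu_\infty}\equiv1$ and $P_\mu\equiv D_\mu$. As $R$ is arbitrarily large, (6) and Lemma 4 prove Theorem B. ∎

## 5. The index in a cone

The Dynkin diagram is a tree, so we can choose signs $\nu_i=\pm1$ that differ on adjacent nodes. Let $\mathcal C$ consist of the nonnegative $f\in C(S^2)^n$ such that, on each circle $|z|=s$, the function $\nu_if_i$ is even in $\theta=\arg z$ and nonincreasing on $[0,\pi]$.

On a circle, the convolution of two symmetric nonincreasing functions is symmetric nonincreasing. This is clear for indicators of arcs, and follows in general by superposition. Since $a_{ij}\le0$ for $i\neq j$, all maps in §3 preserve $\mathcal C$ when the weights and cutoffs are radial.

Write $Z^{\mathcal C}$ for the mass series in $\mathcal C$. Write $Z^{\mathcal C,\iota}$ for the series in its part invariant under $\iota(z)=1/\bar z$.

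**Lemma 7.** $Z^{\mathcal C}(\mu_\infty,\mu_\infty)\equiv Z^{\mathcal C,\iota}(\mu_\infty,\mu_\infty)\equiv E$.

*Proof.* The argument is the same in both classes. Let $r_i<R$ be nonintegers. We must show that $\operatorname{ind}T_r$ is 1 if all $r_i<1$, and 0 otherwise.

Deform $A$ through $A_s=2I+s(A-2I)$, $0\le s\le1$. The proofs of (4), (5) and Proposition 3(b) apply to these matrices. We claim that no limit of fixed points has an atom.

There is none at a pole, by (4). By monotonicity, any other atom of $\sigma_i$ lies on $\theta=0$ if $\nu_i=1$, and on $\theta=\pi$ if $\nu_i=-1$. Adjacent components therefore have no atom at that point. Absorbing them into $\eta$, Lemma 2 for the matrix $(2)$ gives $m_i\in\mathbb N$. So there are finitely many atoms, and $(A_sm)_i=2m_i>1$. By (5), $\sigma_i$ is purely atomic. Then $r_i\in\mathbb N$, a contradiction.

The index is thus a product of scalar indices. A factor with $r_i<1$ is 1, by Lemma 4. For a factor with $r=r_i>1$, we may assume $\nu_i=1$.

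On the unit sphere let $\xi=\sin\vartheta\cos\theta$, where $\vartheta$ is the colatitude. Deform the weight to $h=(\sin\vartheta)^{2\Lambda-2}e^{\xi}$ through the factors $e^{s\xi}$. This preserves the scalar cone. For $Y=\nabla\xi$ we have $\operatorname{div}Y=-2\xi$ and $(Y_x+Y_y)G=\xi(x)+\xi(y)$. So (3) is the Kazdan–Warner identity

$$\int\Big(|\nabla\xi|^2+(2\Lambda-2)\frac{\cos^2\vartheta}{\sin\vartheta}\cos\theta\Big)d\sigma=2(1-r)\int\xi\,d\sigma.$$

On each latitude, the density of $\sigma$ has nonnegative integral against $\cos\theta$. The left side is therefore positive and the right side is nonpositive. There is no fixed point in the cone, and the factor is 0. ∎

**Proposition 8.** Let $\ell\ge\kappa-1$ be an integer and $\mu=\mu_0/\ell$. Then

$$Z^{\mathcal C}(\mu,\mu)=\frac{D_\mu(x)^2}{E(x)},\qquad Z^{\mathcal C,\iota}(\mu,\mu)=\frac{D_\mu(x^2)}{\prod_i(1+x_i)}.$$

*Proof.* The highest root takes the value $(\kappa-1)/\ell\le1$ on $\mu$. So $\mu$ lies in the closed fundamental alcove of $W\ltimes\mathbb Z^n$, and it has minimal norm in its orbit $W\mu+\mathbb Z^n$.

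Every exponent $m$ of $Z^{\mathcal C}(\mu,\mu_\infty)$ has $\mu-m$ in this orbit. Lemma 6 gives $Z^{\mathcal C}(\mu,\mu_\infty)\equiv D_\mu$.

Apply Lemma 5 with maxima at the poles and a band at the equator. With polar factors $Q_\mu$ and band factors $N,N'$, it gives

$$Z^{\mathcal C}(\mu,\mu')\equiv Q_\mu Q_{\mu'}N,\qquad Z^{\mathcal C,\iota}(\mu,\mu)\equiv Q_\mu(x^2)N'.$$

By Lemma 7, $Q_\mu/Q_{\mu_\infty}\equiv D_\mu/E$. The two required series are therefore $(D_\mu/E)^2E$ and $(D_\mu/E)(x^2)\,E(x)$. ∎

We now remove the sources by passing to the cover $\Pi(z)=z^\ell$. Since $1+\gamma_i=1/\ell$, the measures $\Pi^*\omega_i$ are smooth and positive. Put $\psi=L(z)-L(z^\ell)/\ell$, a smooth radial $\iota$-invariant function. If $\sigma$ has mass $r/\ell$, then (7) gives

$$G(\Pi^*\sigma_j)=(G\sigma_j)\circ\Pi+r_j\psi+\text{const}.$$

Take the smooth radial weights $\omega_i^0=e^{-(Ar)_i\psi}\,\Pi^*\omega_i$, and let $T_0$ be the map $T_r$ for these weights. Let $\mathcal C_\ell$ be the set of functions $f\circ\Pi$, $f\in\mathcal C$, that have mass $r$. The map $f_i\mapsto e^{(Ar)_i\psi}f_i\circ\Pi$ conjugates $T_{r/\ell}$, on the slice of $\mathcal C$ of mass $r/\ell$, to $T_0$ on $\mathcal C_\ell$.

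Since $D_\mu(x^\ell)=D(x)$, Lemma 4 and Proposition 8 give

$$\operatorname{ind}(T_0,\mathcal C_\ell)=\text{the coefficient in Theorem C}.\tag{9}$$

For the disc, this holds with $\iota$-invariant functions and mass $2r$.

## 6. Proof of Theorem C

We treat the sphere. For the disc, replace $r$ by $2r$ and restrict to $\iota$-invariant functions throughout.

Fix positive weights and nonintegers $r_i$. Let $X\subset C(S^2)^n$ be the convex set of nonnegative $f$ of mass $r$, and let $T=T_r$. Define the free energy

$$F(f)=\sum_id_i\int f_i\log f_i\;\omega_i-\mathcal E(f),\qquad \mathcal E(f)=\frac12\sum_{i,j}d_ia_{ij}\iint G\,d\sigma_i\,d\sigma_j.$$

The quadratic form $\mathcal E$ is nonnegative. With $H(g)=\sum d_i\int g_i\log(g_i/(Tf)_i)\,\omega_i$, direct expansion gives

$$F(g)-F(f)=H(g)-H(f)-\mathcal E(g-f)\qquad(f,g\in X).$$

The function $H$ is convex and $H(Tf)=0$. By Pinsker's inequality,

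$$F\big((1-t)f+tTf\big)\le F(f)-ct\|f-Tf\|_{L^1}^2\qquad(0\le t\le1).\tag{10}$$

For $k\in\{0,1,\dots\}$ and $t\in[0,1]$ put $T^{k+t}=(1-t)T^k+tT^{k+1}$. These maps depend continuously on $k+t$ and do not increase $F$.

### A compactness property

**Lemma 9.** For some $\delta>0$, the set $B=\{Tf: f\in X,\ F(f)-F(Tf)\le\delta\}$ is bounded in $L^2$. If $T$ has no fixed point, $\delta$ can be chosen so that $B$ is empty.

*Proof.* By (10), it suffices to consider a sequence with $\|f^k-Tf^k\|_{L^1}\to0$. We show that a subsequence of $Tf^k$ is bounded in $L^2$, and that $T$ has a fixed point.

Write $(Tf^k)_i=\lambda_i^ke^{u_i^k}$. Pass to limits $\sigma$, $\lambda$ and $u=AG\sigma$, as in Proposition 3. Lemma 2 still applies, because the additional error tends to zero in $L^1$. So the atoms have integer masses and are finite in number.

By the Brezis–Merle estimate, $\sigma_i=\lambda_ie^{u_i}\omega_i$ away from the atoms. Since $r_i\notin\mathbb N$, every $\lambda_i$ is positive and every $e^{u_i}$ is integrable.

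Suppose there is an atom of mass $m$ at $z=0$, and put $\sigma'=\sigma-m\delta_0$. By (5), $\alpha_i(m)\le1$ for all $i$. These numbers are integers and $(m,m)>0$, so $I=\{i:\alpha_i(m)=1\}$ is nonempty.

For $j\notin I$ we have $\alpha_j(m)\le0$. Then $e^{u_j}\in L^2$ near $0$, by Brezis–Merle, and $G\sigma_j'$ is bounded there.

Choose $c_i>0$, $i\in I$, with sum 1 and $\sum_{i\in I}c_ia_{ij}\ge0$ for $j\in I$. The normalized coefficients of the sum of the positive roots of the subsystem $I$ have this property. As $G$ is bounded below, near $0$ we get

$$\sum_{i\in I}c_iu_i=-2\log|z|+\sum_j\Big(\sum_{i\in I}c_ia_{ij}\Big)G\sigma_j'+O(1)\ge-2\log|z|-C.$$

By convexity, $\sum c_ie^{u_i}\ge c|z|^{-2}$. This contradicts integrability.

So there are no atoms. By Brezis–Merle, $Tf^k$ is bounded in $L^2$, and its weak limit is a continuous fixed point of $T$. ∎

In particular, $F$ is bounded on $B$, and $T(B)$ is relatively compact in $X$.

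Let $F_0,B_0,\delta$ be these objects for the radial weights $\omega^0$ of §5. Choose $C_0>0$ with $|F_0|\le C_0$ on $B_0$, and put $a=-C_0-1$. For $Y\subset X$ define

$$\widehat Y=\{(f,t)\in Y\times[-1,1]:\ t\ne0\ \text{ or }\ F_0(f)<a\}.$$

This set is open in $Y\times[-1,1]$. The relative Künneth formula gives $\widetilde H_*(\widehat X)\cong H_*(X,\{F_0<a\})$. The rotation group $\mathbb Z_\ell$ acts on $\widehat X$.

Assume now that (1) has no solution for the given weights. We show that the index (9) is zero.

### Step 1: $\widehat X$ is acyclic

Identify the spaces $X$ for the two choices of weights through the measures $\sigma$. Then $|F-F_0|\le C$.

By Lemma 9, $T$ lowers $F$ by a fixed positive amount everywhere. The maps $T^s$ thus push each compact set into any sublevel, so $H_*(X,\{F<c\})=0$ for every $c$.

On $\{F_0<a\}$, the map $T_0$ lowers $F_0$ by at least $\delta$. Hence

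$$H_*(X,\{F_0<a-2C\})\to H_*(X,\{F_0<a\})$$

is an isomorphism. It factors through $H_*(X,\{F<a-C\})=0$. So $\widehat X$ is acyclic.

### Step 2: a compact map homotopic to the identity

Put $s(f)=3+(F_0(f)-a+3)_+/\delta$ and $\Theta f=T_0^{s(f)}f$. We claim:

$(*)$ If $F_0(\Theta f)\ge a-2$, then $F_0(f)>a$, and $\Theta f$ lies in a fixed compact subset of $X$.

Let $k=\lfloor s(f)\rfloor$. If each of the first $k-1$ iterations lowered $F_0$ by more than $\delta$, we would have $F_0(\Theta f)<a-3$. So there is a last $j\le k-1$ with $T_0^jf\in B_0$, and $F_0(f)\ge-C_0>a$.

The next $k-1-j$ iterations each lower $F_0$ by more than $\delta$, between the levels $C_0$ and $a-2$. So $k-j$ is bounded by a constant $J$. Both $T_0^kf$ and $T_0^{k+1}f$ lie in the relatively compact set $\bigcup_{i=1}^{J+1}T_0^iB_0$. This proves $(*)$.

Let $b:X\to[0,1]$ be a continuous function of $F_0$, equal to 0 where $F_0\ge a-1$ and to 1 where $F_0\le a-2$. Let $f_0\in X$ be the constant density for $\omega^0$. For $(f,t)\in\widehat X$ put

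$$g=\Theta f,\qquad\tau=b(g)+(1-b(g))\operatorname{sgn}t,\qquad\Psi(f,t)=\big((1-\tau_+)g+\tau_+f_0,\ \tau\big).$$

By $(*)$, $b(g)=1$ near every point of $\widehat X$ with $t=0$. So $\Psi$ is continuous.

To join the identity to $\Psi$, first move $f$ to $g$ along the maps $T_0^s$. Then move $t$ linearly to $\tau$. Finally move $g$ linearly to the first coordinate of $\Psi$. Each stage stays in $\widehat X$: the first does not increase $F_0$; in the second, $\tau=\operatorname{sgn}t$ whenever $F_0(g)\ge a$; and the third moves only points with $\tau>0$. This homotopy is $\mathbb Z_\ell$-equivariant and preserves $\widehat{\mathcal C_\ell}$.

If $t>0$ or $F_0(g)\le a-2$, then $\Psi(f,t)=(f_0,1)$. Otherwise $\tau=2b(g)-1$, and $\Psi(f,t)$ is a continuous $\widehat X$-valued function of $g$, which lies in a compact set. So the image of $\Psi$ lies in a compact subset of $\widehat X$.

Cover this compact set by a finite invariant family of small balls. A partition of unity maps it equivariantly to the nerve, and the nerve maps affinely back into $\widehat X$. The composite is linearly homotopic to the inclusion. Thus $\widehat X$ is an equivariant homotopy retract of a finite $\mathbb Z_\ell$-complex.

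### Step 3: Smith theory

Let $\ell$ be a power of the prime $p$, and use coefficients $\mathbb F_p$. For a finite $\mathbb Z_p$-complex, restriction to the fixed set is an isomorphism on Borel cohomology in all large degrees [Br, Ch. VII]. This property passes to equivariant homotopy retracts, hence to $\widehat X$.

By Step 1, the Borel cohomology of $\widehat X$ has dimension one in each degree. In large degrees, that of the fixed set has dimension equal to the total Betti number of the fixed set. So $\widehat X^{\mathbb Z_p}$ is $\mathbb F_p$-acyclic.

Repeating this with the quotient groups, we find that $\widehat X^{\mathbb Z_\ell}$ is $\mathbb F_p$-acyclic. Its integral homology is finitely generated.

### Step 4: rearrangement

For $f\in X^{\mathbb Z_\ell}$, regard $f_i$ on each circle $|z|=s$ as a function of $\ell\theta$. Replace it by its symmetric decreasing rearrangement if $\nu_i=1$, and by its symmetric increasing rearrangement if $\nu_i=-1$. Rearrangement preserves continuity and is 1-Lipschitz in the sup norm. This defines a retraction $f\mapsto f^*$ of $X^{\mathbb Z_\ell}$ onto $\mathcal C_\ell$.

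Since the weights are radial, masses and entropies are unchanged. On invariant densities, $G$ acts as $-\frac2\ell\log|z^\ell-z'^\ell|$ plus radial terms. This kernel is symmetric decreasing in $\ell(\theta-\theta')$.

The Riesz inequality on the circle [BT] says that, for such a kernel, the interaction of two functions does not decrease when both are rearranged decreasingly. Applied to one function and the negative of another, it shows that the interaction does not increase when they are rearranged oppositely.

The diagonal entries of $A$ are positive. Its nonzero off-diagonal entries are negative and join nodes of opposite sign. Hence $\mathcal E(f^*)\ge\mathcal E(f)$, and $F_0(f^*)\le F_0(f)$.

So $\widehat{\mathcal C_\ell}$ is a retract of $\widehat X^{\mathbb Z_\ell}$. By Step 3, $\chi(\widehat{\mathcal C_\ell})=1$.

### Step 5: the Lefschetz formula

The space $\widehat{\mathcal C_\ell}$ is open in a convex set, and $\Psi$ is a compact self-map of it homotopic to the identity. The Lefschetz theorem for compact maps of ANRs [GD] gives $\operatorname{ind}\Psi=\chi(\widehat{\mathcal C_\ell})=1$.

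The only fixed point of $\Psi$ with $t>0$ is $(f_0,1)$. The map is constant near it, so its index is 1.

A fixed point with $t\le0$ has $\Theta f=f$. By (10), $T_0f=f$, so $f\in B_0$ and $t=-1$. Near these points, $\Psi(f,t)=(\Theta f,-1)$. Moving the exponent $s(f)$ linearly to 1 gives a locally compact homotopy from $\Theta$ to $T_0$, with the same fixed points throughout. Therefore

$$1=\operatorname{ind}\Psi=1+\operatorname{ind}(T_0,\mathcal C_\ell).$$

The index (9) vanishes. This proves Theorem C. ∎

## 7. Proof of Theorem A

**Part 2.** Take $\ell=\kappa$, a power of the prime $p$, and $K=\lfloor r\rfloor$. The polynomial $D^2/E$ has degree $4\mu_{0,i}-1$ in $x_i$. Let $\Sigma(K)$ be the sum of its coefficients with exponents congruent to $K$ modulo $\kappa$. Since $K_i\ge4\mu_{0,i}-\kappa$, every such exponent is at most $K$. So $\Sigma(K)$ is the coefficient in Theorem C. We show that it is $\pm1$ modulo $p$.

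The polynomial $D^2/E$ is a product of $2|\Phi^+|-n=n(\kappa-1)$ factors $1-x^\beta$. Work in

$$\mathbb F_p[x]/(x_i^\kappa-1)=\mathbb F_p[t]/(t_i^\kappa),\qquad t_i=x_i-1.$$

Each factor lies in the ideal $(t_1,\dots,t_n)$. The product is therefore a scalar multiple of

$$\prod_it_i^{\kappa-1}=\prod_i(1+x_i+\dots+x_i^{\kappa-1}).$$

Hence $\Sigma(K)$ modulo $p$ is independent of $K$.

We evaluate it at $K=2\mu_0=\sum_{\Phi^+}\beta$. Summing over $n$-tuples $x$ of $\kappa$-th roots of unity,

$$\Sigma(2\mu_0)=\pm\kappa^{-n}\sum_{D(x)\ne0}\frac{|D(x)|^2}{E(x)}.$$

We use the identity $\sum_{w}\prod_i(1-x^{we_i})^{-1}=1$, a case of Brion's formula. To check it, note that the left side is $W$-invariant, with at most simple poles along the reflecting hypersurfaces. It is therefore a Laurent polynomial. It tends to 1 as $x\to0$, because each $w\ne1$ makes some $we_i$ negative. So its exponents are nonnegative, and $W$-invariance leaves only the exponent 0.

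Averaging over $W$ now gives

$$\Sigma(2\mu_0)=\pm\frac{\kappa^{-n}}{|W|}\sum_x|D(x)|^2.$$

The point $\mu_0/\kappa$ lies in the open fundamental alcove. So the $|W|$ exponents $\mu_0-w\mu_0$ of $D$ are distinct modulo $\kappa$. By Parseval's identity, $\Sigma(2\mu_0)=\pm1$.

**Part 1.** Here $\kappa=3$ and $\mu_0=(1,1)$, so part 2 covers $r_1,r_2>1$. If $K=(0,k)$, take $\ell=2$. The coefficient in Theorem C is that of $x_2^k$ in $1/(1+x_2)$, namely $(-1)^k$. The case $K=(k,0)$ is symmetric.

**Part 3.** Put $K=\lfloor2r\rfloor$. With $\ell=3$, the series in Theorem C is

$$\frac{1+x_1+x_2+x_1x_2-x_1^2x_2^2-x_1^3x_2^2-x_1^2x_2^3-x_1^3x_2^3}{(1+x_1^3)(1+x_2^3)}.$$

Each of the six classes of $K$ modulo 3 with $3\nmid K_1+K_2$ contains exactly one exponent of the numerator. If $K_1,K_2\ge1$, that exponent is at most $K$, so the coefficient is $\pm1$.

If $K_1=0$, take $\ell=2$ instead. The relevant series is $(1+x_2)/(1+x_2^2)$, all of whose coefficients are $\pm1$. The case $K_2=0$ is symmetric. ∎

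**Scope.** Theorem C is only a sufficient condition. These results do not settle existence for all parameters on the disc or the projective plane, or on the sphere for the other Lie algebras. Sources on the boundary are not treated.
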